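# The support of an arbitrary Grothendieck polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which monomials occur in the Grothendieck polynomial of any permutation. The support is cut out by inequalities whose upper bounds are the dimensions of the row projections of a variety attached to the Rothe diagram. We compute these dimensions by a Horn-type recursion, and also in deterministic polynomial time. Every Littlewood–Richardson coefficient is, up to sign, a monomial coefficient of a Grothendieck polynomial, so the problem contains Horn's problem. We also prove the coefficient-sum conjecture of Mészáros, Setiabrata and St. Dizier, and saturation for all refined Littlewood–Richardson coefficients in type A.

## 1. Introduction

Let $\delta=(n-1,\dots,1,0)$. The Grothendieck polynomials $\mathfrak G_w=\sum_\alpha c_\alpha x^\alpha$, for $w\in S_n$, are defined by $\mathfrak G_{w_0}=x^\delta$ and
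$$\mathfrak G_w=\partial_i\big((1-x_{i+1})\mathfrak G_{ws_i}\big)\qquad\text{if }w(i)<w(i+1).$$
The lowest homogeneous component is the Schubert polynomial $\mathfrak S_w$. We write $\mathfrak G_w^{\rm top}$ for the highest. For $I\subseteq[n]$ put $\alpha(I)=\sum_{i\in I}\alpha_i$ and $I^c=[n]\setminus I$.

### Previous results

Fink, Mészáros and St. Dizier determined $\operatorname{supp}\mathfrak S_w$ [FMS]. Adve, Robichaux and Yong showed that membership in it is decidable in polynomial time [ARY]. Pechenik, Speyer and Weigandt found the degree and a leading monomial of $\mathfrak G_w$ [PSW].

Mészáros, Setiabrata and St. Dizier [MSS] asked for the structure of $\operatorname{supp}\mathfrak G_w$ and made six conjectures.

- Conjectures 1.1–1.4 were proved by Nguyen-Dang and Wang [NW]. Using volume polynomials, they showed that the support is the set of lattice points of a generalized polymatroid. Cid-Ruiz extended this to double Grothendieck polynomials [CR].
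- Conjecture 1.5 was proved by Pechenik and Satriano [PS].
- Conjecture 1.6 was known for special classes, including fireworks [MSS] and zero-one [CFY] Grothendieck polynomials.

Thus the support is cut out by inequalities $y(I)\le\alpha(I)\le z(I)$. To our knowledge, there was no general combinatorial rule or deterministic efficient algorithm for $z(I)$. Explicit supports were known for Grassmannian [EY], vexillary [HMSS], fireworks [CS] and multiplicity-free [CCMM] permutations, and for some further families [H]. The polytopes that describe Schubert supports do not suffice in general [HMSS].

### New results

Let $D(w)=\{(i,c):c<w(i),\ i<w^{-1}(c)\}$ be the Rothe diagram, with columns $D_c\subseteq[n]$. Let $\mathbb C^{D(w)}$ be the space of $n\times n$ matrices supported on $D(w)$. Let $B$ be the group of invertible upper triangular matrices, and let $\pi_I$ be projection to the rows in $I$. Define
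$$Y_w=\overline{\{fZ:\ f\in B,\ Z\in\mathbb C^{D(w)}\}},\qquad d_w(I)=\dim\pi_I(Y_w).$$
Let $\sigma_w(I)$ be the sum over $c$ of the largest size of a matching between $I$ and $D_c$, where $p\in I$ may be matched to $i\in D_c$ only if $p\le i$.

**Theorem A.** For every $w\in S_n$ and $\alpha\in\mathbb N^n$, we have $c_\alpha\ne0$ if and only if
$$\ell(w)-\sigma_w(I^c)\le\alpha(I)\le d_w(I)\qquad\text{for all }I\subseteq[n].$$
The degree of $\mathfrak G_w$ in the variables $(x_i)_{i\in I}$ is $d_w(I)$.

The following recursion computes $d_w(I)$. Define $h=h(w)\in\mathbb N^n$ by letting $h_p+1$ be the length of the longest increasing subsequence of $w$ starting at position $p$. Put $k=1+\max h_p$ and $\Omega=[n]\times[k]$. Fix $I$. For $S,T\subseteq\Omega$ set
$$\theta(S)=\#\{(p,l)\in S:l\le h_p\}-\#\{(p,l)\in S:p\notin I\},$$
$$\begin{aligned}\langle S,T\rangle={}&\#\{(p,l)\in S,\ (p,l')\in T:\ l'\le l\}\\&-\#\{(p-1,l)\in S,\ (p,l')\in T:\ l'<l\ \text{ or }\ l'=l\ne h_p+1\}.\end{aligned}$$
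We define *full* and *null* sets by induction on size. A *splitting* of $S$ is a full subset $T$ such that $S\setminus T$ is null and $\langle T,S\setminus T\rangle=0$.

- The empty set is both full and null.
- A set $S$ with a splitting $T\ne\emptyset,S$ is neither.
- Any other nonempty $S$ is full if $\theta(S)\ge0$, and null if $\theta(S)<0$.

**Theorem B.**

1. The set $\Omega$ has a splitting, and $d_w(I)=\delta(I)-\theta(T)$ for every splitting $T$ of $\Omega$.
2. Given $w$ in one-line notation, one can compute $d_w(I)$, and decide whether $c_\alpha\neq0$, in deterministic polynomial time. Nonvanishing of coefficients of Demazure atoms, with the index in unary, is also decidable in deterministic polynomial time.

The next result explains why the answer is more intricate than for Schubert polynomials.

**Theorem C.** Let $\lambda,\mu,\nu$ be partitions with at most $m$ parts and $|\lambda|+|\mu|=|\nu|$. There are explicit $w\in S_n$ and $\alpha$, with $n=O(m+|\nu|)$, such that $|c_\alpha|$ is the Littlewood–Richardson coefficient $c^\nu_{\lambda\mu}$.

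Theorem A also settles the remaining conjecture of [MSS].

**Theorem D** ([MSS, Conjecture 1.6]). For every $w$ and every $\beta\in\operatorname{supp}\mathfrak G_w^{\rm top}$, we have $\sum_{\alpha\le\beta}c_\alpha=1$.

Finally, for $w\in S_m$ let $c^\nu_{\lambda\mu}(w)$ be the multiplicity of $V_\nu$ in the $GL_m$-submodule of $V_\lambda\otimes V_\mu$ generated by $v_\lambda\otimes v_{w\mu}$. Kushwaha, Raghavan and Viswanath proved saturation for these numbers when $w$ is 312-avoiding, 231-avoiding, or a commuting product of such permutations [KRV]. The case $w=w_0$ is the Knutson–Tao theorem [KT]. The method of Theorem B removes the restriction.

**Theorem E.** For every $w\in S_m$, if $c^{N\nu}_{N\lambda,N\mu}(w)>0$ for some $N\ge1$, then $c^\nu_{\lambda\mu}(w)>0$.

## 2. Tools

We work over $\mathbb C$. "General" means in a suitable dense Zariski open set.

**Polymatroids** [Schr]. For an integral polymatroid rank function $\rho$ on $[n]$, let $\operatorname{Bas}(\rho)$ be the set of *bases*. These are the integer vectors $\gamma$ with $\gamma(I)\le\rho(I)$ for all $I$, and equality for $I=[n]$. We use these facts.

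- $\rho(I)$ is the maximum of $\gamma(I)$ over all bases.
- An integer vector $\alpha$ lies below a base if and only if $\alpha(I)\le\rho(I)$ for all $I$. It lies above a base if and only if $\alpha(I)\ge\rho([n])-\rho(I^c)$ for all $I$.
- For a linear space $H$ of matrices with $n$ rows, $I\mapsto\dim\pi_I(H)$ is a rank function. For each base $\gamma$, some nonzero Plücker coordinate of $H$ uses exactly $\gamma_p$ entries of row $p$, for all $p$ (Rado).

Taking $H$ to be a general tangent space of $Y_w$ shows that $d_w$ is a rank function.

**The extreme degrees.** By [FMS], $\operatorname{supp}\mathfrak S_w=\operatorname{Bas}(\sigma_w)$. By [PSW, Theorem 1.1], $\deg\mathfrak G_w=|\delta|-|h(w)|$.

**Demazure atoms.** For $h\in\mathbb N^n$, put $A_h=x^h$ if $h$ is weakly increasing, and $A_h=-x_i\partial_iA_{s_ih}$ if $h_i>h_{i+1}$. These are the Demazure atoms, with the variables and the index reversed.

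The polynomial $A_h$ is the character of van der Kallen's module $M_h$ ([vdK]; see [KhM, §3]). This module over the lower triangular Lie algebra is generated by a vector $\xi$ of weight $h$, with defining relations
$$E_{qp}^{\max(1,\,h_p-h_q)}\,\xi=0\qquad(p<q).\tag{1}$$
If $h_i\le h_{i+1}+1$ for all $i$, then every simple root vector kills $\xi$, so $A_h=x^h$.

**Intervals.** The next lemma is known from [NW, CR]. For completeness we recall a proof, following Brion [Br] and Cid-Ruiz.

**Lemma 2.1.** If $\alpha^0\le\alpha\le\beta$ and $c_{\alpha^0}c_\beta\ne0$, then $c_\alpha\ne0$.

*Proof.* We may assume $\beta=\alpha+e_i$. Projectivize the rows of the matrix Schubert variety to obtain $X\subseteq(\mathbb P^{n-1})^n$. It is irreducible with rational singularities. Its $K$-class is $\mathfrak G_w$, where $x_p$ is the class of a hyperplane in the $p$th factor [KM].

In a resolution of $X$, let $X_\alpha$ be the preimage of $\prod_p\mathbb P^{\alpha_p}$, cut out by hyperplanes with indeterminate coefficients. Over the field of these coefficients, $X_\alpha$ is empty or smooth and irreducible, and $\mathcal L=\mathcal O(1,\dots,1)$ is nef and big on it. Since $\chi(\mathbb P^d,\mathcal O(-1))$ is $1$ for $d=0$ and $0$ for $d>0$, we have $c_\alpha=\chi(X_\alpha,\mathcal L^{-1})$. Kawamata–Viehweg vanishing and Serre duality give $|c_\alpha|=h^0(X_\alpha,\omega\otimes\mathcal L)$.

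As $c_{\alpha^0}\ne0$, the variety $X_\alpha$ is nonempty. As $c_\beta\ne0$, the sheaf $\omega\otimes\mathcal L\otimes\mathcal O(e_i)$ on $X_\beta$ has a nonzero section. Its restriction to the generic hyperplane section $X_\alpha$ is nonzero. By adjunction, $c_\alpha\ne0$. ∎

## 3. Proof of Theorem A

In this section we label column $w(q)$ by $q$. The diagram becomes
$$D=\{(i,q):i<q,\ w(i)>w(q)\},$$
and $Y_w$ consists of strictly upper triangular matrices.

### 3.1. Pipe dreams give independent coordinates

Recall that $\mathfrak G_w=\sum_P(-1)^{|P|-\ell(w)}x^{\operatorname{wt}P}$, summed over pipe dreams with Demazure product $w$, where $\operatorname{wt}P$ counts the cross tiles in each row [FK]. There is no cancellation. Each $P$ contains a reduced pipe dream for $w$, so every element of $\operatorname{supp}\mathfrak G_w$ lies above an element of $\operatorname{supp}\mathfrak S_w$.

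**Proposition 3.1.** If $c_\alpha\ne0$, then $\alpha(I)\le d_w(I)$ for all $I$.

*Proof.* Take $P$ of weight $\alpha$. Trace pipe $i$ from the left end of row $i$, letting two pipes bump at a cross tile if they have already crossed. The Demazure product can be computed from either end of a word, so pipes $i<q$ cross exactly when $(i,q)\in D$.

Label a cross tile by $(p,i,q)$ if it lies in row $p$, pipe $i$ leaves through its right edge, and pipe $q$ leaves through its top. Whether the pipes cross or bump there, we have $p\le i<q$, and they have crossed by the time they leave the tile. Distinct cross tiles have distinct pairs $(p,q)$. It suffices to prove that the corresponding entries
$$(fZ)_{pq}=\sum_{i'\ge p,\ (i',q)\in D}f_{pi'}z_{i'q}$$
are algebraically independent.

Let $o_p(i)\in[n]$ be the position of pipe $i$ in the left-to-right order in which pipes enter row $p$. Put $t=n+1$. Give $f_{pi}$ weight $o_p(i)\,t^{2(n-p)+1}$. Give $z_{iq}$ weight $t^{2(n-p')}$, where $p'$ is the row in which $i$ and $q$ cross.

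Fix a tile $(p,i,q)$. The unique lightest term of $(fZ)_{pq}$ is indexed by the $i'$ that minimizes $o_p(i')$ among those that cross $q$ in row $p$ or below. Any such $i'$ leaves row $p$ to the right of $q$. If $o_p(i')<o_p(i)$, then $i'$ would have to pass through the right edge of our tile, which is occupied by $i$. Hence the lightest term is $f_{pi}z_{iq}$.

Order the tiles from bottom to top, and from left to right in each row. A tile where the pipes cross is the first whose monomial involves $z_{iq}$. At a tile where they bump, pipe $i$ enters row $p$, so that tile is the first whose monomial involves $f_{pi}$. The lightest terms therefore have linearly independent exponent vectors, which proves algebraic independence. ∎

### 3.2. The conormal space

Write $\mathbb C^l\subseteq\mathbb C^k$ for the span of the first $l$ basis vectors. Let $R_h$ be the space of tuples $g=(g_2,\dots,g_n)$ of upper triangular $k\times k$ matrices in which the $(h_p+1)$st diagonal entry of $g_p$ is zero. Write $g_{jp}=g_j\cdots g_{p+1}$, with $g_{pp}=1$.

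Each $g\in R_h$ defines an action of lower triangular $n\times n$ matrices $v$ on $\bigoplus_{p=1}^n\mathbb C^k$:
$$(va)_j=\sum_{p\le j}v_{jp}\,g_{jp}a_p .$$
Put $H=\bigoplus_p\mathbb C^{h_p}$, and let $\rho_g(J)=\dim\pi_J(vH)$ for general $v$. This is a rank function with $\rho_g([n])=|h|$.

**Proposition 3.2.** For $h=h(w)$ there is $g^0\in R_h$ such that, for all $I$,
$$d_w(I)=\delta(I)-|h|+\rho_{g^0}(I^c).$$

*Proof.* Let $(f,Z)$ be general, and let $z_i$ be the rows of $Z$. The differential of $(f,Z)\mapsto fZ$ has image $fT$, where $T=\mathbb C^D+\operatorname{Lie}(B)Z$. Thus $d_w(I)=\dim\pi_I(fT)$.

Let $\mathbb C^{>p}$ be the span of $e_{p+1},\dots,e_n$. The strictly upper triangular matrices form the space $\bigoplus_p\mathbb C^{>p}$, which we pair with itself entrywise. Define
$$K_p=\{y\in\mathbb C^{>p}:z_i\cdot y=0\text{ for all }i>p\},\qquad K_p(c)=\{y\in K_p:y_q=0\text{ if }w(q)\le c\}.$$
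The annihilator of $T$ is $N=\bigoplus_pK_p(w(p))$. The annihilator of $fT$ is $vN$, where $v=(f^{\mathsf T})^{-1}$ acts by $(va)_j=\sum_{p\le j}v_{jp}\,a_p|_{>j}$. The annihilator of $\pi_I(fT)$ consists of the elements of $vN$ that vanish outside the rows $I$. Therefore
$$d_w(I)=\delta(I)-\dim N+\dim\pi_{I^c}(vN).\tag{2}$$

The space $K_p(c)$ is the kernel of the square submatrix of $Z$ indexed by $\{q>p:w(q)>c\}$, because rows with $w(i)\le c$ vanish in these columns. Partially order this index set by the relation $D$. The rank of the submatrix is the size of a largest matching in its support. By the theorems of König and Dilworth, its nullity is the size of a largest antichain. So $\dim K_p(c)$ is the length of the longest increasing subsequence of $w(p+1),\dots,w(n)$ with entries greater than $c$.

As $c$ varies, the spaces $K_p(c)$ run through a complete flag of $K_p$. Choose adapted bases. Then $K_p$ is identified with some $\mathbb C^l\subseteq\mathbb C^k$, and $N$ is identified with $H$.

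Truncation maps $K_{p-1}(c)$ into $K_p(c)$, whose dimension is no larger. Its matrix, extended by zero to $\mathbb C^k$, is therefore an upper triangular matrix $g^0_p$. For $c=w(p)-1$ the two dimensions are $h_p+1$ and $h_p$, so the required diagonal entry vanishes. Now (2) is the claimed formula. ∎

**Proposition 3.3.** For every $g\in R_h$, we have $\operatorname{Bas}(\rho_g)\subseteq\operatorname{supp}A_h$.

*Proof.* Let $\xi$ span $\bigwedge^{|h|}H$. It has weight $h$. For $p<q$, the operator $E_{qp}$ has square zero on $\bigoplus\mathbb C^k$, and it maps $H$ into the subspace $g_q\mathbb C^{h_p}$ of the $q$th summand. Since $g_q\mathbb C^{h_q+1}\subseteq\mathbb C^{h_q}$, the induced map from $H$ to $(\bigoplus\mathbb C^k)/H$ has rank at most $\max(0,h_p-h_q-1)$.

This rank bounds the degree in $t$ of $\exp(tE_{qp})\xi$. Hence $\xi$ satisfies (1) and generates a quotient of $M_h$. If $\gamma\in\operatorname{Bas}(\rho_g)$, Rado's theorem shows that $v\xi$ has a nonzero component of weight $\gamma$. So $\gamma$ is a weight of $M_h$. ∎

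### 3.3. Conclusion

Proposition 3.2 gives $d_w([n])=\deg\mathfrak G_w$ and $\delta-\operatorname{Bas}(d_w)=\operatorname{Bas}(\rho_{g^0})$. For general $g\in R_h$ we have $\rho_{g^0}\le\rho_g$. The three propositions therefore give
$$\delta-\operatorname{supp}\mathfrak G_w^{\rm top}\ \subseteq\ \delta-\operatorname{Bas}(d_w)\ \subseteq\ \operatorname{Bas}(\rho_g)\ \subseteq\ \operatorname{supp}A_h.\tag{3}$$
The next statement, which is close to the recursion for Rajchgot polynomials in [PSW], shows that the two ends agree.

**Proposition 3.4.** $\mathfrak G_w^{\rm top}$ is a nonzero scalar multiple of $x^\delta A_{h(w)}(x_1^{-1},\dots,x_n^{-1})$.

*Proof.* Use descending induction on $\ell(w)$. If $h_i\le h_{i+1}+1$ for all $i$, then $A_h=x^h$, and (3) proves the claim.

Otherwise choose $i$ with $h_i\ge h_{i+1}+2$. Then $w(i)<w(i+1)$, and no longest increasing subsequence with a given starting position uses both $i$ and $i+1$. Hence $h(ws_i)=s_ih$. The polynomials $\mathfrak G_w$ and $\mathfrak G_{ws_i}$ thus have equal degree, so $\mathfrak G_w^{\rm top}=-\partial_i(x_{i+1}\mathfrak G_{ws_i}^{\rm top})$. Since $x_{i+1}x^\delta$ is symmetric in $x_i$ and $x_{i+1}$, every polynomial $F$ satisfies
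$$\partial_i\big(x_{i+1}x^\delta F(x^{-1})\big)=x^\delta\,(-x_i\partial_iF)(x^{-1}).$$
Take $F=A_{s_ih}$. ∎

All inclusions in (3) are therefore equalities. In particular, $\operatorname{supp}\mathfrak G_w^{\rm top}=\operatorname{Bas}(d_w)$, and for general $g\in R_h$ and general $v$,
$$d_w(I)=\delta(I)-\dim\ker\big(\pi_{I^c}\circ v|_H\big).\tag{4}$$

*Proof of Theorem A.* The upper inequalities say that $\alpha$ lies below an element of $\operatorname{supp}\mathfrak G_w^{\rm top}$. The lower ones say that it lies above an element of $\operatorname{supp}\mathfrak S_w$. They are necessary by §3.1 and sufficient by Lemma 2.1. Each bound $d_w(I)$ is attained by a base of $d_w$. ∎

## 4. Filtered chains and Theorem B

We now compute the kernel in (4). The argument adapts Schofield's theory of general quiver representations [Scho] to filtration-preserving maps.

### 4.1. A Hall-type formula

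A *chain* $K$ consists of finite-dimensional spaces $K_1,\dots,K_n$, filtrations $0=K_p^0\subseteq\dots\subseteq K_p^m=K_p$, and filtration-preserving maps $g_p:K_{p-1}\to K_p$. Subchains carry the induced filtrations, and quotients carry the image filtrations. The *type* $\mathbf d=(\dim K_p^r)_{p,r}$ is additive over a subchain and its quotient.

Write $\operatorname{Hom}_F$ for filtration-preserving maps. Chains of type $\mathbf d$ are parametrized by the vector space $R_{\mathbf d}=\bigoplus_p\operatorname{Hom}_F(K_{p-1},K_p)$. For chains $L,Q$ of types $\mathbf e,\mathbf e'$ put
$$\langle\mathbf e,\mathbf e'\rangle=\sum_p\dim\operatorname{Hom}_F(L_p,Q_p)-\sum_p\dim\operatorname{Hom}_F(L_{p-1},Q_p).$$
Counting equations shows that the space of filtered morphisms of chains satisfies
$$\dim\operatorname{Hom}(L,Q)\ge\langle\mathbf e,\mathbf e'\rangle.\tag{5}$$

Let $X_{\mathbf e}$ be the variety of pairs $(K,L)$ with $K\in R_{\mathbf d}$ and $L\subseteq K$ a subchain of type $\mathbf e$. Let $\pi:X_{\mathbf e}\to R_{\mathbf d}$ be the projection.

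**Lemma 4.1.** If nonempty, $X_{\mathbf e}$ is smooth of dimension $\dim R_{\mathbf d}+\langle\mathbf e,\mathbf d-\mathbf e\rangle$. The kernel of $d\pi$ at $(K,L)$ is $\operatorname{Hom}(L,K/L)$.

*Proof.* As filtered spaces, $K_p\cong L_p\oplus K_p/L_p$. So the subspaces $L_p$ of the given type form one orbit of the filtered automorphism group, with tangent space $\operatorname{Hom}_F(L_p,K_p/L_p)$. By the same splitting, $g_pL_{p-1}\subseteq L_p$ imposes exactly $\dim\operatorname{Hom}_F(L_{p-1},K_p/L_p)$ linear conditions on $g_p$. Thus $X_{\mathbf e}$ is a vector bundle of the stated dimension over a product of orbits. Linearizing the conditions with $g$ fixed gives the kernel of $d\pi$. ∎

Fix finite lists of *sources* $(p_s,r_s)$ and *sinks* $j_t$, with repetitions allowed. Let $\mathcal V$ be the space of arrays of scalars $v=(v_{ts})$, indexed by the pairs with $p_s\le j_t$. Define
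$$\Phi_{K,v}:\bigoplus_sK_{p_s}^{r_s}\to\bigoplus_tK_{j_t},\qquad(\Phi_{K,v}\,a)_t=\sum_{s:\ p_s\le j_t}v_{ts}\,g_{j_tp_s}a_s,$$
$$\theta(K)=\sum_s\dim K_{p_s}^{r_s}-\sum_t\dim K_{j_t},\qquad\operatorname{def}(K)=\max_{L\subseteq K}\theta(L).$$
Since Grassmannians are complete, $\operatorname{def}$ is upper semicontinuous on $R_{\mathbf d}$. Write $\operatorname{def}(\mathbf d)$ for its general value, which is also its minimum.

**Theorem 4.2.** For general $(K,v)\in R_{\mathbf d}\times\mathcal V$, we have $\dim\ker\Phi_{K,v}=\operatorname{def}(\mathbf d)$.

*Proof.* Let $\kappa$ be the general kernel dimension. Restricting $\Phi$ to subchains gives $\kappa\ge\operatorname{def}(\mathbf d)$. We prove the reverse inequality by induction on $\sum\dim K_p$, and may assume $\kappa>0$.

Over a dense open subset of $R_{\mathbf d}\times\mathcal V$, the triples $(K,v,a)$ with $\Phi_{K,v}a=0$ form a vector bundle of rank $\kappa$. On a dense open subset of this bundle, the vectors $a_s$ generate a subchain $L$ of constant type $\mathbf e\neq0$.

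Count these triples in another order. First choose $(K,L)\in X_{\mathbf e}$, then generators $a_s\in L_{p_s}^{r_s}$, and then $v$. The vectors $g_{j_tp_s}a_s$ span $L_{j_t}$, so the equation $\Phi_{K,v}a=0$ imposes $\sum_t\dim L_{j_t}$ independent linear conditions on $v$. Lemma 4.1 gives
$$\kappa\le\theta(\mathbf e)+\langle\mathbf e,\mathbf d-\mathbf e\rangle.$$

Take a general triple $(K,v,a)$. Then $v$ is general, so by induction there is a chain $Q$ of type $\mathbf d-\mathbf e$ with $\dim\ker\Phi_{Q,v}=\operatorname{def}(\mathbf d-\mathbf e)$. Because the $a_s$ generate $L$, the map $\phi\mapsto(\phi a_s)_s$ embeds $\operatorname{Hom}(L,Q)$ in $\ker\Phi_{Q,v}$. By (5),
$$\kappa\le\theta(\mathbf e)+\operatorname{def}(\mathbf d-\mathbf e)\le\theta(L)+\operatorname{def}(K/L)\le\operatorname{def}(K)=\operatorname{def}(\mathbf d).\qquad∎$$

To apply this to (4), take $K_p=\mathbb C^k$, and let its $l$th basis vector enter the filtration at level
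$$(n+1)l+\#\{q\le p:h_q=l-1\}.$$
Then $R_{\mathbf d}=R_h$. Take one source $\mathbb C^{h_p}\subseteq K_p$ for each $p$, and one sink for each $j\notin I$. We obtain
$$d_w(I)=\delta(I)-\operatorname{def}(\mathbf d).\tag{6}$$
Types of subchains and subquotients are recorded by their filtration jumps, which form subsets of $\Omega$. Under this identification, $\theta$ and $\langle\,,\rangle$ are the functions of the introduction.

### 4.2. Recognizing a sufficiently general chain

We have $\theta(L+L')+\theta(L\cap L')\ge\theta(L)+\theta(L')$. So each chain $K$ has a largest subchain $K^*$ maximizing $\theta$. Put
$$\eta(L)=\sum_{p,r}\dim L_p^r,\qquad C=\eta(\mathbf d)+1,\qquad\theta'=C\theta+\eta.$$
The function $\theta'$ also comes from lists of sources and sinks. Its unique maximizer is $K^*$, and its maximum is
$$\operatorname{def}'(K)=C\operatorname{def}(K)+\eta(K^*).$$

**Lemma 4.3.** Let $\mathbf e$ be the type of $K^*$, and fix a basis of $R_{\mathbf d}$. One of the following holds.

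1. $\langle\mathbf e,\mathbf d-\mathbf e\rangle=0$, and $K$ minimizes $\operatorname{def}'$ on $R_{\mathbf d}$. In particular, $\operatorname{def}(K)=\operatorname{def}(\mathbf d)$.
2. $\langle\mathbf e,\mathbf d-\mathbf e\rangle<0$, and $\operatorname{def}'(K+t\epsilon)<\operatorname{def}'(K)$ for some basis vector $\epsilon$ and some $t\in\mathbb C$.

*Proof.* For a morphism $\phi:K^*\to K/K^*$ we have $\theta(\operatorname{im}\phi)\ge\theta(K^*)-\theta(\ker\phi)\ge0$. The preimage of $\operatorname{im}\phi$ in $K$ thus maximizes $\theta$, which forces $\phi=0$. By Lemma 4.1, $\pi$ is an immersion at $(K,K^*)$, and $\langle\mathbf e,\mathbf d-\mathbf e\rangle\le0$.

If equality holds, then $\pi$ is dominant. A general chain then has a subchain of type $\mathbf e$, so the general value of $\operatorname{def}'$ is at least $\operatorname{def}'(K)$. This gives (1).

Otherwise choose a basis vector $\epsilon$ outside the image of $d\pi$. Suppose that $\operatorname{def}'(K+t\epsilon)\ge\operatorname{def}'(K)$ for all $t$. Choose nonzero $t_i\to0$ such that the subchains $L_i=(K+t_i\epsilon)^*$ have constant type and converge to a subchain $L$ of $K$. Intersections with the filtrations can only grow in the limit, so
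$$\operatorname{def}'(K)\ge\theta'(L)\ge\theta'(L_i)\ge\operatorname{def}'(K).$$
Thus $L=K^*$. Since every filtration step occurs in $\eta$, no intersection grows, and the $L_i$ have type $\mathbf e$. Hence $(K+t_i\epsilon,L_i)\to(K,K^*)$ within $X_{\mathbf e}$. As $\pi$ is an immersion there, $\epsilon$ lies in the image of $d\pi$, a contradiction. ∎

*Proof of Theorem B(1).* This is a Harder–Narasimhan recursion in the spirit of Reineke [R]. Call a type *full* if some chain of that type has $K^*=K$, and *null* if some chain of that type has $K^*=0$. Define splittings of types as in the introduction.

Let $K$ minimize $\operatorname{def}'$. We have $(K^*)^*=K^*$ and $(K/K^*)^*=0$, so by Lemma 4.3 the type of $K^*$ is a splitting.

Conversely, let $\mathbf e$ be a splitting. Choose $L$ of type $\mathbf e$ with $L^*=L$, and $Q$ of type $\mathbf d-\mathbf e$ with $Q^*=0$. A subchain $M\subseteq L\oplus Q$ with image $\overline M$ in $Q$ satisfies $\theta(M)\le\theta(M\cap L)+\theta(\overline M)$. Therefore $(L\oplus Q)^*=L$. By Lemma 4.3, $C\theta(\mathbf e)+\eta(\mathbf e)=\min\operatorname{def}'$. So every splitting has $\theta(\mathbf e)=\operatorname{def}(\mathbf d)$, and all splittings have the same value of $\eta$.

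It follows that exactly one of three things happens for $\mathbf d\ne0$:

- $\mathbf d$ is a splitting of itself. This means that $\mathbf d$ is full, and it implies $\theta(\mathbf d)\ge0$.
- $0$ is a splitting. This means that $\mathbf d$ is null, and it implies $\theta(\mathbf d)<0$.
- There is a splitting other than $0$ and $\mathbf d$.

This is the recursion of the introduction. Now apply (6). ∎

### 4.3. The algorithm

For a linear space $\mathcal B$ of maps with domain $W$, the *noncommutative rank* is
$$\operatorname{ncrk}\mathcal B=\dim W-\max_{U\subseteq W}(\dim U-\dim\mathcal BU).$$
Every element of $\mathcal B\otimes\operatorname{Mat}_b$ has rank at most $b\operatorname{ncrk}\mathcal B$.

We use the theorem of Ivanyos, Qiao and Subrahmanyam [IQS]. For matrices of size at most $N$ over an infinite field, this bound is attained for some $b\le N+1$. Over $\mathbb Q$, the noncommutative rank is computable in deterministic polynomial time. The first statement also shows that the rank is unchanged on passing from $\mathbb Q$ to $\mathbb C$.

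Noncommutative rank is known to test semistability of a given quiver representation (see [Hu]). Lemma 4.3 lets us construct a sufficiently general chain without randomness.

*Proof of Theorem B(2).* Form $\Phi$ from the sources and sinks of $\theta'$, and let $\mathcal B_K=\{\Phi_{K,v}:v\in\mathcal V\}$. The size $N$ of these matrices is polynomial in $n$.

If the components of the vectors in $U$ generate the subchain $L$, then $U\subseteq\bigoplus_sL_{p_s}^{r_s}$ and $\mathcal B_KU=\bigoplus_tL_{j_t}$. Conversely, for any subchain $L$, the space $\mathcal B_K$ maps $\bigoplus_sL_{p_s}^{r_s}$ into $\bigoplus_tL_{j_t}$. Hence $\operatorname{def}'(K)=\dim W-\operatorname{ncrk}\mathcal B_K$. For rational $K$ this is computable in polynomial time.

Use the matrix units as a basis of $R_h$. In case (2) of Lemma 4.3, we may take $t\in\{0,1,\dots,N(N+1)\}$. Indeed, the increase in noncommutative rank is witnessed by a nonzero minor of order at most $N(N+1)$, in an element of $\mathcal B_{K+t\epsilon}\otimes\operatorname{Mat}_b$. Each $g_p$ occurs at most once in each product defining $\Phi$, so the entries are affine in $t$. The minor is thus a nonzero polynomial in $t$ of degree at most $N(N+1)$.

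Start with all maps zero. Try all basis vectors $\epsilon$ and all these values of $t$. Replace $K$ by $K+t\epsilon$ whenever this lowers $\operatorname{def}'$, and repeat. Since $0\le\operatorname{def}'\le N$, there are at most $N$ replacements, and all entries stay polynomially bounded. At termination, Lemma 4.3 gives $\operatorname{def}(\mathbf d)=\lfloor\operatorname{def}'(K)/C\rfloor$, and (6) gives $d_w(I)$.

The function $\sigma_w$ is computed by bipartite matching. The inequalities of Theorem A can now be tested by minimizing the submodular functions $d_w(I)-\alpha(I)$ and $\sigma_w(I^c)+\alpha(I)$. This takes polynomial time [Schr, Chapter 45].

Finally, let $h\in\mathbb N^n$ be arbitrary, let $b=\max h_p$, and put $\hat h=(h,b,b-1,\dots,0)$. Then $\hat h=h(w)$ for the permutation in which, for $p<q$, we have $w(p)<w(q)$ exactly when $\hat h_p>\hat h_q$. Also
$$A_{\hat h}=A_h\,x_{n+1}^bx_{n+2}^{b-1}\cdots x_{n+b}.$$
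This holds for weakly increasing $h$ by the remark after (1), and in general by the defining recursion. Proposition 3.4 therefore reduces the question for atoms to the question for Grothendieck polynomials. ∎

## 5. Littlewood–Richardson coefficients

*Proof of Theorem C.* Write $G_w=(-1)^{\ell(w)}\mathfrak G_w(-x)=\sum|c_\alpha|x^\alpha$. Let $\partial_{(M)}$ be antisymmetrization in $M$ variables followed by division by the Vandermonde determinant, and let $\delta_M=(M-1,\dots,0)$. We use these standard facts (see [FK, Bu]), where $\times$ denotes the block sum of permutations.

- If $w(1)<\dots<w(M)$, and $w^*$ is obtained by reversing these entries, then $G_w=\partial_{(M)}\big(G_{w^*}\prod_{i\le M}(1+x_i)^{i-1}\big)$.
- For $u\in S_m$, we have $G_{u\times u'}=G_uG_{1^m\times u'}$.
- If $w\in S_n$ and $w(1)=n$, then $G_w=x_1^{n-1}G_{w(2)\cdots w(n)}(x_2,x_3,\dots)$.
- If $u$ has no descent except possibly at $m$, then $G_{1^j\times u}(y_1,\dots,y_m,0,0,\dots)=G_u(y_1,\dots,y_m)$.

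Put $\nu^\vee=(\nu_1-\nu_m,\dots,\nu_1-\nu_1)$ and $(\lambda^1,\lambda^2,\lambda^3)=(\lambda,\mu,\nu^\vee)$. In $m$ variables, $c^\nu_{\lambda\mu}$ is the coefficient of the rectangular Schur polynomial $s_{(\nu_1,\dots,\nu_1)}$ in $s_{\lambda^1}s_{\lambda^2}s_{\lambda^3}$.

Let $u_t\in S_{2m+\lambda^t_1}$ be the $m$-Grassmannian permutation of shape $\lambda^t+\delta_m$. Then
$$G_{u_t}(y)=\partial_{(m)}\Big(y^{\lambda^t+2\delta_m}\prod_b(1+y_b)^{b-1}\Big),$$
with top component $(y_1\cdots y_m)^{m-1}s_{\lambda^t}(y)$. Let $u=u_1\times u_2\times u_3\in S_r$, and put
$$N=r-\nu_1-3m+3=3m+3+\lambda_1+\mu_1-\nu_m,\qquad M=m+N.$$
Here $N>0$, because $m\nu_m\le|\nu|\le m(\lambda_1+\mu_1)$. Define
$$w=\big(1,\dots,m,\ \ m+r+1,\dots,m+r+N,\ \ m+u(1),\dots,m+u(r)\big).$$
We claim that $(x_1\cdots x_M)^r$ has coefficient $c^\nu_{\lambda\mu}$ in $G_w$.

Set $x_i=0$ for $i>M$, and write $y=(x_{N+1},\dots,x_M)$. The facts above give $G_{w^*}=x^{\delta_M}(x_1\cdots x_N)^r\prod_tG_{u_t}(y)$. Expand
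$$\prod_b(1+y_b)^N\prod_tG_{u_t}(y)=\sum_\kappa a_\kappa s_\kappa(y).\tag{7}$$
In the formula for $G_w$, antisymmetrize first in $x_1,\dots,x_N$ and in $y$ separately. Using $\partial_{(j)}\big(x^{\delta_j}\prod_i(1+x_i)^{i-1}\big)=1=\partial_{(j)}x^{\delta_j}$, we obtain
$$G_w=\sum_\kappa a_\kappa\,\partial_{(M)}\,x^{\delta_M+(r^N,\kappa)}.$$
Every $\kappa$ in (7) has $\kappa_1\le N+\sum_t(\lambda_1^t+m-1)<N+r$. If $\kappa_1>r$, two exponents coincide and the term vanishes. Otherwise the term is $a_\kappa s_{(r^N,\kappa)}$, which has degree $Mr$ only for $\kappa=(r^m)$. The desired coefficient is therefore $a_{(r^m)}$.

The top component of (7) is $(y_1\cdots y_m)^{r-\nu_1}s_{\lambda^1}s_{\lambda^2}s_{\lambda^3}$, of degree $mr$. Hence $a_{(r^m)}=c^\nu_{\lambda\mu}$. ∎

*Proof of Theorem E.* As in [DW], the required invariant will be a determinant. Let $V=\mathbb C^m$ and $a=\nu_1$. To flags $F,F',F''$ in $V$, associate a list of subspaces $(W_s)$ as follows. For each column of $\lambda$, take the member of $F$ whose dimension is the length of that column. Do the same for $(\mu,F')$ and $(\nu^\vee,F'')$. Then $\sum\dim W_s=am$, and the line $\bigotimes_s\det W_s$ lies in $V_\lambda\otimes V_\mu\otimes V_{\nu^\vee}$.

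By complete reducibility, $c^\nu_{\lambda\mu}(w)>0$ if and only if some equivariant map $V_\lambda\otimes V_\mu\otimes V_{\nu^\vee}\to(\det V)^a$ is nonzero on this line, for some triple with $(F,F')$ in relative position $w$. This then holds for a general such triple.

Apply the criterion to $N\lambda,N\mu,N\nu$. Given $U\subseteq V$, scale $U$ by $t$ and fix a complement. A generator of $\det W_s$ becomes divisible by $t^{\dim(U\cap W_s)}$, while the nonzero value of the equivariant map is multiplied by $t^{Na\dim U}$. So a general triple satisfies
$$\sum_s\dim(U\cap W_s)\le a\dim U\qquad\text{for all }U\subseteq V.\tag{8}$$

We encode such triples by chains of $m$-dimensional spaces. Start with filtration levels $r_1<\dots<r_m$ on the basis vectors. Read a reduced word for $w$, followed by one for $w_0$. For each letter $i$, append two spaces. In the first, lower $r_{i+1}$ to $r_i$. In the second, lower $r_i$ slightly, keeping it above $r_{i-1}$. At the end, rescale the levels to be positive integers.

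A general composite of the two new maps is a general element of the $i$th minimal parabolic subgroup. So a general chain consists of isomorphisms. After identifying its spaces with $V$, the first space, the space after the word for $w$, and the last space carry a general triple $(F,F',F'')$.

Use the $W_s$ as sources, and $a$ copies of the last space as sinks. A subchain is an increasing sequence of subspaces of $V$. Applying (8) to its last member shows that $\operatorname{def}=0$. By Theorem 4.2, the square matrix $\Phi:\bigoplus W_s\to V^a$ is invertible for general $v$.

Let $\iota_s:V\to V^a$ send $x$ to $(v_{ts}x)_t$. The map
$$\bigotimes_s{\textstyle\bigwedge^{\dim W_s}}V\to\det(V^a),\qquad\otimes_s\,\omega_s\mapsto\wedge_s\,\iota_s(\omega_s),$$
is equivariant and nonzero on $\bigotimes_s\det W_s$. Restricting it to $V_\lambda\otimes V_\mu\otimes V_{\nu^\vee}$ gives $c^\nu_{\lambda\mu}(w)>0$. ∎

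## 6. Proof of Theorem D

Columns now have their original labels. We show that setting variables equal to $1$ corresponds to setting rows equal to zero.

**Lemma 6.1.** Let $[n]=S\sqcup J$. There is $u\in S_n$, with $D(u)$ contained in the first $|S|$ rows, such that:

1. $\mathfrak G_w|_{x_j=1\ (j\in J)}=\mathfrak G_u\big((x_i)_{i\in S}\big)$.
2. For general $f\in B$, the space $f\mathbb C^{D(w)}\cap\ker\pi_J$, with the rows $J$ deleted, equals $f'\mathbb C^{D(u)}$ for an invertible upper triangular $f'$.

*Proof.* First let $J=\{j\}$. For $i=j,j+1,\dots,n-1$ in turn, put the entries of $w$ in positions $i,i+1$ in increasing order. Call the result $u$.

For any polynomial $F$, the polynomials $\partial_i((1-x_{i+1})F)$ and $F$ agree at $x_i=1$. So sorting positions $i,i+1$ does not change the specialization at $x_i=1$. After sorting, the Grothendieck polynomial is symmetric in $x_i,x_{i+1}$, so the argument $1$ can be moved to position $i+1$. Since no Grothendieck polynomial for $S_n$ involves $x_n$, this proves (1).

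The sorting pass carries the running maximum to the right. Hence column $c$ of $D(u)$ is obtained from $D_c$ by deleting its least element $i_0\ge j$, if there is one, and subtracting $1$ from the later elements.

Let $f_i$ be the columns of $f$, and scale those with $i\ge j$ to have $j$th coordinate $1$. For $i<j$ put $f'_i=f_i$. For $i>j$ put $f'_i=f_i-f_{m(i)}$, where $m(i)$ is the position of the largest of $w(j),\dots,w(i-1)$. After deleting coordinate $j$, these vectors are the columns of an invertible upper triangular matrix $f'$.

If $i\in D_c$ and $i>i_0$, then $m(i)\in D_c$. So the vectors $f'_i$, for $i\in D_c\setminus\{i_0\}$, form a basis of the part of $\operatorname{span}(f_i:i\in D_c)$ with zero $j$th coordinate. This proves (2).

The same argument works for $b\times b$ matrices $f$ when $D(w)$ lies in the first $b$ rows. The map $f\mapsto f'$ commutes with left multiplication by upper triangular matrices on the remaining rows, so it is dominant. We may therefore iterate over the elements of $J$. ∎

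**Lemma 6.2.** $\deg\big(\mathfrak G_w|_{x_j=1\ (j\in J)}\big)\le d_w([n])-d_w(J)$.

*Proof.* Let $y=fZ$ be a general point of $Y_w$. The fiber of $\pi_J$ through $y$ has dimension $d_w([n])-d_w(J)$. Put $\Lambda=f\mathbb C^{D(w)}\cap\ker\pi_J$, and let $B_S\subseteq B$ be the upper triangular group on the rows $S$. The fiber contains $B_S(y+\Lambda)$.

Let $y_S$ be the part of $y$ in the rows $S$. The set $B_S(ty_S+\Lambda)$ is independent of $t\ne0$ and has the dimension of $B_S(y+\Lambda)$. By semicontinuity of the rank of a differential, this is at least its dimension at $t=0$. By Lemma 6.1(2) and Theorem A, the latter is $\dim Y_u=\deg\mathfrak G_u$. Now apply Lemma 6.1(1). ∎

*Proof of Theorem D.* Inclusion–exclusion gives
$$\sum_{\alpha\le\beta}c_\alpha=\sum_{S\subseteq[n]}(-1)^{|S|}\sum_{\alpha:\ \alpha_i>\beta_i\ \forall i\in S}c_\alpha .$$
Let $S\ne\emptyset$ and $J=S^c$. The inner sum is a sum of coefficients of $\mathfrak G_w|_{x_j=1\ (j\in J)}$ in degrees greater than $\beta(S)$. By Theorem A,
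$$\beta(S)=d_w([n])-\beta(J)\ge d_w([n])-d_w(J).$$
So the inner sum vanishes by Lemma 6.2. The term $S=\emptyset$ is $\mathfrak G_w(1,\dots,1)$, which equals $1$ by Lemma 6.1(1) with $J=[n]$. ∎
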